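\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{natbib}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\hh}{\widehat h}
\newcommand{\kb}{\overline k}

\begin{document}

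\title[Integrating algebraic functions in polynomial time]{Integrating algebraic functions in polynomial time via reduced divisors and heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm which decides in polynomial time whether the integral of an algebraic function defined over a number field is elementary, and which, if so, returns the integral in closed form. The degree, the genus, and the number field are all part of the input. The classical method of Risch, Davenport, and Trager uses integral bases and Riemann-Roch spaces to reduce the problem to deciding whether certain divisors are torsion. The known bounds for its running time are exponential. Our main tool is a height estimate: each torsion class contains a divisor whose bit size is polynomial in that of the curve. This keeps repeated doubling in the Jacobian under control, so that principal and torsion divisors can be recognized in polynomial time, even if their multiplicities are written in binary. A projector computed from traces of the residues replaces their splitting field. Further applications concern Riemann-Roch spaces, the polynomial Pell equation, and algebraic solutions of first order linear differential equations.
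\end{abstract}

\keywords{Algebraic function, symbolic integration, integral basis, Riemann-Roch space, torsion divisor, height}

\maketitle

\section{Introduction}

Let $F$ be an algebraic function field of one variable over $\CC$, let $x\in F$ be non-constant, and let $\omega=\varphi\,dx$, with $\varphi\in F$. The integral $\int\omega$ is called \emph{elementary} if $\varphi$ has an antiderivative which is built from elements of $F$ by finitely many algebraic operations, exponentials, and logarithms. The shape of such an antiderivative is prescribed by the following result (see \citet{Rosenlicht} for a proof):

\begin{theorem}[Liouville]\label{thm:liouville}
The integral $\int\omega$ is elementary iff there are $u\in F$, $\psi_j\in F^*$, and $c_j\in\CC$ such that
\[
\omega=du+\sum_j c_j\,\frac{d\psi_j}{\psi_j}.
\]
\end{theorem}

\begin{remark}\label{rem:indep}
Passing to a basis of the $\Z$-module generated by the $c_j$, and replacing the $\psi_j$ by power products, we may suppose that the $c_j$ are linearly independent over $\Q$.
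\end{remark}

We are concerned with the cost of deciding whether such a representation exists. Let $k\subset\CC$ be a number field, and let $f\in k[X,Y]$ be absolutely irreducible and monic in $Y$. We write $C$ for the smooth projective curve with function field
\[
k(C)=k(x)[y]=k(X)[Y]/\langle f\rangle,
\]
$g$ for its genus, and $J$ for its Jacobian. Polynomials are given by dense lists of coefficients, all algorithms are deterministic, and time is measured in bit operations.

\begin{example}\label{ex:main}
For $f=Y^2-X^3-1$, we have
\[
\int\frac{(x+1)\,dx}{(x-2)\,y}
=\frac13\log(x+1)+\frac23\log\frac{(y-2x+1)(y-x-1)}{x(x+1)}-\log(x-2).
\]
This formula exists because $(2,3)$ is a torsion point of the elliptic curve $C$.
\end{example}

The problem goes back to \citet{Abel}. \citet{Risch} showed that it is decidable (see also \citet{BD}), and \citet{Davenport} and \citet{Trager} turned his outline into algorithms. Integration is one of the original reasons for computing integral bases: Trager's algorithm starts from such a basis, and uses it to remove multiple poles and to construct functions with prescribed divisors. By now, there are very efficient algorithms for integral bases, due to \citet{vanHoeij}, \citet{BDLP}, and \citet{PW}, and for the Riemann-Roch spaces derived from them \citep{Hess}.

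The method as a whole, however, meets three obstacles. First, it forms divisors from a $\Q$-basis for the span of the residues of $\omega$, and the residues may generate a field of exponential degree. Second, it has to decide whether these divisors are torsion. Their multiplicities may be exponentially large, and the bounds for their orders obtained by reduction modulo primes are exponential in $g$. Third, while repeated doubling brings the number of Riemann-Roch computations down to a polynomial, each of them multiplies the available bound for the bit size of the coefficients. To the best of our knowledge, no polynomial time algorithm has been known, not even for hyperelliptic integrals. For instance, the complexity bound of \citet{Combot} for superelliptic integrals is exponential in $g$.

Our main result is the following:

\begin{theorem}\label{thm:A}
There is a polynomial time algorithm which, given $k$, $f$, and a differential $\omega$ of $k(C)$, decides whether $\int\omega$ is elementary. If so, it returns a representation as in Theorem~\ref{thm:liouville}, where each pair $(c_j,\psi_j)$ is given over its own number field.
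\end{theorem}

In particular, an elementary integral always has a closed form of polynomial length. The theorem rests on a result about Riemann-Roch spaces of divisors of degree zero. In stating it, we suppose that a point $P_0\in C(k)$ is given, which can be arranged by extending $k$.

\begin{theorem}\label{thm:B}
Let $D$ be a $k$-rational divisor of degree zero whose multiplicities are given in binary. In polynomial time, we can
\begin{enumerate}
\item decide whether $D$ is principal and, if so, find $\phi_0,\dots,\phi_l\in k(C)$ with $D=\dv\prod_j\phi_j^{2^j}$;
\item decide whether $D$ is torsion and, if so, find an integer $N\geq1$ such that $ND$ is principal.
\end{enumerate}
\end{theorem}

This, in turn, comes from an estimate which removes the third obstacle. Let $\hh$ be the canonical height on $J(k)$, as constructed in Section~\ref{sec:heights}.

\begin{theorem}\label{thm:C}
Every class $c\in J(k)$ contains a $k$-rational divisor whose bit size is bounded by a polynomial in $\hh(c)$ and the bit size of $k$ and $f$. In particular, every torsion class in $J(k)$ contains a divisor of polynomial bit size.
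\end{theorem}

The point is that the polynomial does not depend on the genus. The closest earlier results come from Arakelov theory: \citet{EC} obtained polynomial height bounds for torsion classes on modular curves, \citet{Javanpeykar} bounded the relevant invariants of arbitrary curves polynomially in the Belyi degree, and \citet{Holmes} compared naive and canonical heights on hyperelliptic Jacobians. We borrow their strategy of using arithmetic intersection numbers to produce small representatives, in the spirit of \citet{Faltings}. The description of the canonical height via the diagonal is that of \citet{Mumford}. What is new is that we get all required estimates from linear algebra on Riemann-Roch spaces of polynomial dimension, which makes them polynomial in the size of $f$. Representing a function as a product along a chain of doublings is due to \citet{Miller}, and Theorem~\ref{thm:B}(1) has a counterpart for the multiplicative group in \citet{Ge}.

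The paper is organized as follows. In Section~\ref{sec:tools}, we fix our encodings and collect the subroutines which we take from the literature. In Section~\ref{sec:local}, we show that, at each place of $k$, the size of a function at a point is determined by the distances from that point to the zeros of the function. Summing over the places, we prove Theorem~\ref{thm:C} in Section~\ref{sec:heights}. Section~\ref{sec:torsion} contains the proof of Theorem~\ref{thm:B}. In Section~\ref{sec:integration}, we explain how to avoid the splitting field of the residues, and we state the integration algorithm. We have not optimized the exponents, and we have not implemented the algorithm.

\section{Encodings, Riemann-Roch Spaces, and Reduced Divisors}\label{sec:tools}

\subsection{Encodings}
The field $k=\Q(\theta)$ is given by the minimal polynomial of an algebraic integer $\theta$ and a rectangle isolating $\theta$. Elements of $k$ are written in the power basis, and functions as $\sum_{i<n}a_i(x)y^i/b(x)$, where $n=\deg_Yf$. A closed point $Q$ of $C$ is given by the monic irreducible polynomial $q\in k[X]$ above which it lies (or by $q=\infty$), and by its position in the list produced by Lemma~\ref{lem:tools}(1) below. A point of $C(\kb)$ is a closed point $Q$ together with a $k$-embedding of $k(Q)$ into $\CC$. Unless we say otherwise, the multiplicities of a divisor are written in unary.

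Linear algebra, resultants, and factorization over number fields take polynomial time (see \citet{Lenstra} for the latter). Hence, so does forming the compositum of a bounded number of number fields in $\CC$.

\begin{notation}
A real number is \emph{small} if its absolute value is bounded by a fixed polynomial in the length of the input. An object is \emph{short} if the length of its encoding is small. We write $h$ for the absolute logarithmic Weil height, defined by means of maximum norms. For $P\in C(\kb)$, we set $h(P)=h(x(P))$, where $h(\infty)=0$. The \emph{weight} of a divisor $A=\sum a_PP$ over $\kb$ is $\sum|a_P|$, and we set $h(A)=\sum a_Ph(P)$.
\end{notation}

Whatever is computed in polynomial time from short data is short. We will use this repeatedly to bound heights.

\begin{remark}\label{rem:short}
An element of $k$ is short iff its height is small. Hence, a $k$-rational divisor is short iff its weight and the heights of its points are small. Two short non-constant functions $x,x'$ satisfy a short irreducible polynomial equation, so that $h(x'(P))$ is at most a small multiple of $h(x(P))+1$. The condition above is therefore unaffected if we replace $x$ by $x'$.
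\end{remark}

\subsection{Riemann-Roch Spaces}
The following is well known.

\begin{lemma}\label{lem:tools}
In polynomial time, we can
\begin{enumerate}
\item list the closed points above a given $q$, with their residue fields, and expand a given function at these points up to an order given in unary;
\item compute the divisor of a function or differential, and the residues of a differential;
\item compute a basis for the Riemann-Roch space $L(A)$ of a divisor $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \citet{Chistov}, the Puiseux expansions of $f$ at a root of $q$, or at infinity, can be computed up to a given order in polynomial time, each over a number field of small degree. This gives orders and residues. The zeros and poles of a function $\phi$ lie above infinity or above the denominators in the characteristic polynomials of $\phi^{\pm1}$ over $k(x)$.

For (3), we follow \citet{Coates}. There is a short $b\in k[X]$ such that $b(x)L(A)$ is integral over $k[x]$. Each element of $L(A)$ is then of type $\sum_{i<n}a_i(x)y^i/(b\cdot\disc_Yf)$, where the conditions at infinity bound the degrees of the $a_i$ by a small number. The expansions turn membership in $L(A)$ into a short linear system.

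It remains to group the expansions into closed points. Let $A$ be a sufficiently high small multiple of a fiber of $x$ other than the one above $q$, and evaluate a basis for $L(A)$ at an expansion belonging to $Q$. The values generate $k(Q)$, and the $k$-linear relations between them describe $L(A-Q)$, which determines $Q$.
\end{proof}

\subsection{Reduced Divisors}
Let $P_0\in C(k)$, and let $A$ be a $k$-rational divisor of degree zero. The least $e$ with $L(A+eP_0)\neq0$ satisfies $0\le e\le g$, and this space is then spanned by a single function $\phi^{-1}$.

\begin{definition}
We call $\red(A)=A-\dv\phi$ the \emph{reduction} of $A$.
\end{definition}

\begin{remark}\label{rem:red}
The reduction depends only on the class of $A$, and it is zero iff $A$ is principal. By Lemma~\ref{lem:tools}, we can compute $\red(A)$ and $\phi$ in polynomial time. Hence, if the class of $A$ contains \emph{some} divisor of bit size $s$, then the bit size of $\red(A)$ is polynomial in $s$ and the size of $k,f,P_0$.
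\end{remark}

\section{Norms, Distances, and the Diagonal}\label{sec:local}

If $g=0$, then $J=0$ and Theorem~\ref{thm:C} is trivial. In this section and the next one, we suppose that $g\geq1$. All bounds will be polynomial in the length of the input and in auxiliary parameters, such as $m$ and $T$ below or the weight of a divisor. We use them for small values of these parameters only.

\subsection{Choosing the Plane Model}
Let $H$ be the polar divisor of $x$, which has degree $n$. We may assume that there is a short differential $\omega_0$ with
\[
\dv\omega_0=\gamma H,\qquad\gamma\in\{0,1\}.
\]
Indeed, if $g=1$, take $\gamma=0$. If $g\geq2$, let $\omega_0=\eta_0,\dots,\eta_{g-1}$ be a short basis for the regular differentials. As the canonical system has no base points, there is a small integer $j$ such that $\omega_1=\sum_i j^i\eta_i$ has no zero in common with $\omega_0$. Take $\omega_1/\omega_0$ as the new $x$. A new $y$ is obtained by scaling a linear combination of the old coordinates, and a new $f$ by elimination. By Remark~\ref{rem:short}, this change is harmless. In both cases,
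\begin{equation}\label{eq:degrees}
\gamma n=2g-2\qquad\text{and}\qquad 3n\geq2g+1 .
\end{equation}
We set $V_m=L(mH)$ and fix a short basis for each $V_m$.

\subsection{Notation}
For each place $v$ of $k$, let $\CC_v$ be the completed algebraic closure of $k_v$, with the absolute value $|\cdot|$ extending the standard one on $\Q$. Let $d_v=[k_v:\Q_v]/[k:\Q]$. A \emph{small constant} is a family of real numbers $\alpha_v\geq1$, almost all equal to $1$, such that $\sum_vd_v\log\alpha_v$ is small. We write $a\ll b$ if $a\le\alpha_vb$ at each $v$, with a small constant which does not depend on the points and functions over $\CC_v$ under consideration. We write $a\asymp b$ if $a\ll b\ll a$.

If $\beta$ is a short algebraic number, then all its conjugates in $\CC_v$ have absolute value $\ll1$. A product of a small number of small constants is a small constant. So is a factor $2^{\text{small}}$ at the infinite places.

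For a polynomial $p$ over $\CC_v$, and for $t\in V_m\otimes\CC_v$, we write $|p|$ and $|t|$ for the maximum norm of the coefficients. For $P\in C(\CC_v)$, we set
\[
\|t\|(P)=\frac{|t(P)|}{\max(1,|x(P)|)^m},
\]
extended by continuity to the points of $H$. Similarly, the chordal distance $\ch(a,b)=|a-b|/(\max(1,|a|)\max(1,|b|))$ extends to $\mathbb P^1(\CC_v)$.

We need two facts on polynomials in one variable. By the lemmas of Gauss and Gelfond (see \citet[Section 1.6]{BG}),
\begin{equation}\label{eq:gelfond}
|p_1\cdots p_s|\asymp|p_1|\cdots|p_s|
\end{equation}
if $s$ and the degrees are small, with equality at the finite places. Furthermore, if $S\subset\{1,\dots,T\}$ and $\deg p<\#S$, then
\begin{equation}\label{eq:lagrange}
|p|\ll\max_{j\in S}|p(j)|.
\end{equation}
Here, the constant does not depend on $S$ since all denominators in Lagrange's formula divide $T!$.

\subsection{The Norm of a Function}
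We write $\Nm t\in\CC_v[X]$ for the norm of $t\in V_m\otimes\CC_v$ with respect to $x$.

\begin{lemma}\label{lem:norm}
Let $t\in V_m\otimes\CC_v$. Then:
\begin{enumerate}
\item If $S\subset\{1,\dots,T\}$ and $\#S>mn$, then $\sup_P\|t\|(P)\ll\max_{x(P)\in S}\|t\|(P)$.
\item We have $|t|\asymp\sup_P\|t\|(P)\asymp|\Nm t|^{1/n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The characteristic polynomial $Z^n+\sum_i\sigma_iZ^{n-i}$ of $t$ has coefficients $\sigma_i\in\CC_v[X]$ of degree $\le im$. The usual bound for its roots and \eqref{eq:lagrange} give
\[
\sup_P\|t\|(P)\ll\max_i|\sigma_i|^{1/i}\ll\max_{x(P)\in S}\|t\|(P).
\]
This proves (1), and it shows that $|\Nm t|^{1/n}\ll\sup\|t\|$. For the elements of our basis for $V_m$, the $\sigma_i$ are short. Hence, $\sup\|t\|\ll|t|$ for all $t$.

It remains to show that $|\Nm t|\gg1$ if $|t|=1$. Set $r=mn$, and choose a small integer $x_0$ which is not a root of $\disc_Yf$. Expanding $t$ at the $n$ points above $x_0$, we get power series $t_1,\dots,t_n$ in $z=x-x_0$ whose product is $(\Nm t)(x_0+z)$. Let $a_i$ and $b_i$ be the truncations of $t_i$ modulo $z^{r+1}$ and $z^{rn+1}$, respectively. The linear maps $t\mapsto a_i$ and $t\mapsto b_i$ are given by short matrices over extensions of $k$ of degree $\le n$. Since $C$ is geometrically irreducible, a non-zero element of $V_m\otimes\CC_v$ vanishes to order at most $r$ at any point. So $t\mapsto a_i$ is injective and has a short left inverse. It follows that $|a_i|\geq\alpha^{-1}$ and $|b_i|\le\alpha$ for a small constant $\alpha=\alpha_v$.

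For $0<\varepsilon\le\alpha^{-2}$, consider the norm $|\sum p_jz^j|_\varepsilon=\max|p_j|\varepsilon^j$. We have
\[
|a_i|_\varepsilon\geq\varepsilon^r/\alpha\qquad\text{and}\qquad
|b_i-a_i|_\varepsilon\le\alpha\varepsilon^{r+1}\le\alpha^2\varepsilon\,|a_i|_\varepsilon .
\]
Since \eqref{eq:gelfond} also holds for $|\cdot|_\varepsilon$, with the same constant, this gives
\[
\Big|\prod b_i-\prod a_i\Big|_\varepsilon\le\alpha'\alpha^2\varepsilon\,\Big|\prod a_i\Big|_\varepsilon,
\]
where $\alpha'\geq1$ is a small constant which equals $1$ at the finite places. Now $\prod a_i$ has degree at most $rn$, and $\prod b_i$ agrees with $(\Nm t)(x_0+z)$ up to this degree. At an infinite place, take $\varepsilon=1/(2\alpha'\alpha^2)$. At a finite place, let $\varepsilon$ tend to $\alpha^{-2}$ from below. In both cases, we obtain
\[
|\Nm t|\gg|(\Nm t)(x_0+z)|\gg\Big|\prod a_i\Big|_\varepsilon\gg\varepsilon^{rn}\alpha^{-n}\gg1.\qedhere
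\]
\end{proof}

\subsection{The Diagonal}
Let $\Delta\subset C\times C$ be the diagonal, and let $\cM=\cO(3H)\boxtimes\cO(3H)$. We regard sections of $\cM$ and of $\cM(\pm\Delta)$ as rational functions of $(P,Q)$. Writing $x_1=x(P)$ and $x_2=x(Q)$, we define the norm $\|\cdot\|(P,Q)$ of such a function by dividing its absolute value by $\max(1,|x_1|)^3\max(1,|x_2|)^3$.

By \eqref{eq:degrees}, $3H$ is very ample and non-special. Hence, $\cM(-\Delta)$ is globally generated, and, by the K\"unneth formula, the positive powers of $\cM$ have no higher cohomology. The exact sequence
\begin{equation}\label{eq:sequence}
0\longrightarrow\cM\longrightarrow\cM(\Delta)\longrightarrow\cO_\Delta((6-\gamma)H)\longrightarrow0
\end{equation}
is, thus, exact on global sections, and $\cM(\Delta)$ is globally generated as well.

The space $H^0(\cM(-\Delta))$ is the kernel of the multiplication map $V_3\otimes V_3\to V_6$. So it has a short basis $(\lambda_i)$. The space $H^0(\cM(\Delta))$ consists of the functions $\kappa=\mu/(x_1-x_2)$, with $\mu\in V_4\otimes V_4$, such that $\kappa\lambda_i\in V_6\otimes V_6$ for all $i$. These are linear conditions on $\mu$. So there is a short spanning set $(\kappa_j)$, which we choose to be stable under exchanging $P$ and $Q$. In these terms, the surjection in \eqref{eq:sequence} sends $\kappa$ to the function $\mu(P,P)\,\omega_0/dx\in V_{6-\gamma}$.

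\begin{definition}
The \emph{distance} between $P,Q\in C(\CC_v)$ is $\delta(P,Q)=\max_i\|\lambda_i\|(P,Q)$.
\end{definition}

\begin{lemma}\label{lem:diag}
We have $\ch(x_1,x_2)\ll\delta(P,Q)\ll1$. If $P\neq Q$, then
\[
\max_j\|\kappa_j\|(P,Q)\asymp\delta(P,Q)^{-1}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:norm}(2) gives $\delta\ll1$ and $\|\kappa_j\lambda_i\|\ll1$. The functions $(x_1-x_2)x_1^ax_2^b$, with $a,b\in\{0,2\}$, are short linear combinations of the $\lambda_i$. This gives $\ch\ll\delta$.

The products $\kappa_j\lambda_i$ generate $\cM^2$, so three general linear combinations of them have no common zero. Their Koszul complex
\[
0\longrightarrow\cM\longrightarrow(\cM^3)^{\oplus3}\longrightarrow(\cM^5)^{\oplus3}\longrightarrow\cM^7\longrightarrow0
\]
is exact on global sections. Hence, each $x_1^ax_2^b$, with $a,b\in\{0,21\}$, is a linear combination of the $\kappa_j\lambda_i$ with coefficients in $V_{15}\otimes V_{15}$. The coefficients solve a short linear system and may, thus, be taken to be short. At every point, one of these four monomials has norm $1$ as a section of $\cM^7$. We conclude that $\max_{i,j}\|\kappa_j\lambda_i\|\gg1$.
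\end{proof}

We can now prove the analogue of the factorization of a polynomial into linear factors. By the \emph{zero divisor} of $t\in V_m$, we mean $\dv t+mH$.

\begin{proposition}\label{prop:factor}
Let $0\neq t\in V_m\otimes\CC_v$ have the zero divisor $Q_1+\dots+Q_r$, where $r=mn$. Then, for all $P\in C(\CC_v)$,
\[
\|t\|(P)\asymp|t|\prod_{i=1}^r\delta(P,Q_i).
\]
\end{proposition}

\begin{proof}
Suppose that $|t|=1$, and take $T=r+(m+3r)n+1$. By Lemma~\ref{lem:norm}(2), we have $|\Nm t|\asymp1$. By \eqref{eq:lagrange}, there is a set $S$, containing all but at most $r$ of the integers $1,\dots,T$, such that $|(\Nm t)(j)|\gg1$ for $j\in S$.

Let $P$ be a point with $x(P)=j\in S$. The number $(\Nm t)(j)$ is the product of the $n$ values of $t$ on the fiber, each of which is $\ll1$. So $\|t\|(P)\asymp1$. On the other hand, \eqref{eq:gelfond} gives $|(\Nm t)(j)|\asymp\prod_i\ch(j,x(Q_i))$. So $\prod_i\delta(P,Q_i)\asymp1$ by Lemma~\ref{lem:diag}.

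Restrict the $\kappa_j$ and $\lambda_j$ to $C\times\{Q_i\}$, first dividing by $x_2^3$ if $|x(Q_i)|>1$. This gives functions $\kappa_j^{(i)}\in L(3H+Q_i)$ and $\lambda_j^{(i)}\in L(3H-Q_i)$. For any choice of indices $j_1,\dots,j_r$, we therefore have
\[
t^+=t\prod_i\kappa^{(i)}_{j_i}\in V_{m+3r}\otimes\CC_v,\qquad
t^-=t^{-1}\prod_i\lambda^{(i)}_{j_i}\in V_{3r-m}\otimes\CC_v.
\]
By the previous paragraph and Lemma~\ref{lem:diag}, $\|t^\pm\|\ll1$ on $x^{-1}(S)$. Since $\#S>(m+3r)n$, Lemma~\ref{lem:norm}(1) shows that $\|t^\pm\|\ll1$ everywhere. Taking the maximum over all choices of indices, we get $\|t\|(P)\ll\prod_i\delta(P,Q_i)$ from $t^+$, and the opposite inequality from $t^-$.
\end{proof}

\section{Divisor Classes and Heights}\label{sec:heights}

We write $a\lesssim b$ if $a-b$ is at most a small number which does not depend on the points and functions over $\kb$ under consideration, and $a\approx b$ if $a\lesssim b\lesssim a$. Sums $\sum_wd_w$ run over the places of a number field containing all data. If $a_w\ll b_w$, then $\sum_wd_w\log a_w\lesssim\sum_wd_w\log b_w$, whatever this field is. For $0\neq t\in V_m\otimes\kb$, we write $h(t)$ for the projective height of its coordinate vector.

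\subsection{A Pairing on Divisors}
The $\kappa_j$ define a morphism $\kappa$ from $C\times C$ to a projective space. For $P,Q\in C(\kb)$, we set
\[
\langle P,Q\rangle=h(\kappa(P,Q))-3h(P)-3h(Q).
\]
This is symmetric, and we extend it bilinearly to divisors.

\begin{lemma}\label{lem:pairing}
Let $P,Q\in C(\kb)$, and let $0\neq t\in V_m\otimes\kb$ have the zero divisor $Z$. Then:
\begin{enumerate}
\item If $P\neq Q$, then $\langle P,Q\rangle\approx-\sum_wd_w\log\delta_w(P,Q)$.
\item $\langle P,P\rangle\approx-\gamma h(P)$.
\item $|\langle P,Q\rangle|\lesssim3h(P)+3h(Q)$.
\item $h(Z)\approx n\,h(t)$.
\item $\langle P,Z\rangle\approx m\,h(P)+h(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P\ne Q$, then $\langle P,Q\rangle=\sum_wd_w\log\max_j\|\kappa_j\|_w(P,Q)$. So (1) follows from Lemma~\ref{lem:diag}.

By \eqref{eq:sequence}, the restriction of $\kappa$ to $\Delta$ is given by a short spanning set for $V_{6-\gamma}$. This space contains $1$ and $x^{6-\gamma}$, so the maximum of the norms of the spanning functions is $\asymp1$. Hence, $h(\kappa(P,P))\approx(6-\gamma)h(P)$, which is (2).

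The lower bound in (3) is clear from the definition. For $P\neq Q$, the sum in (1) equals $3h(P)+3h(Q)$ minus the height of the point $(\lambda_i(P,Q))_i$. Together with (2), this gives the upper bound.

For (4), note that $h(Z)\approx h(\Nm t)$ by \eqref{eq:gelfond}, and apply Lemma~\ref{lem:norm}(2).

For (5), write $Z=Q_1+\dots+Q_r$. Restrict the $\kappa_j$ to $C\times\{Q_i\}$, this time dividing by $x_2^3$ only if $x(Q_i)=\infty$. As in the proof of Proposition~\ref{prop:factor}, form the products $t^+\in V_{m+3r}\otimes\kb$, one for each choice of indices. By that proposition and Lemma~\ref{lem:diag}, at each place,
\[
\max\|t^+\|(P)\asymp|t|\prod_{x(Q_i)\neq\infty}\max(1,|x(Q_i)|)^3 .
\]
This holds off $Z$ and, by continuity, for all $P$. The $t^+$ define the Segre product of the morphisms $\kappa(\,\cdot\,,Q_i)$. Summing over the places, we therefore get
\[
\sum_ih(\kappa(P,Q_i))-(m+3r)h(P)\approx h(t)+3h(Z),
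\]
which is (5).
\end{proof}

\begin{proposition}\label{prop:tate}
There is a symmetric bilinear form $B$ on $J(\kb)$ such that
\[
B([A],[A'])\approx-\langle A,A'\rangle
\]
for all divisors $A,A'$ of degree zero and small weight.
\end{proposition}

\begin{proof}
Let $\phi\in\kb(C)$ have a divisor of small weight. For a suitable small $m$, there is a non-zero $t'\in V_m\otimes\kb$ such that $t=\phi t'\in V_m\otimes\kb$. By Lemma~\ref{lem:pairing}(5), we have $\langle P,\dv\phi\rangle\approx h(t)-h(t')$ for all $P$. Hence,
\begin{equation}\label{eq:principal}
\langle A,\dv\phi\rangle\approx0
\end{equation}
if $A$ has degree zero and small weight.

In each class $c$, choose a divisor $A_c=E_c-gH$ with $E_c$ effective, and set $\beta(c,c')=-\langle A_c,A_{c'}\rangle$. By \eqref{eq:principal}, $\beta$ is bilinear up to a small error which does not depend on the classes. So Tate's limit
\[
B(c,c')=\lim_{j\to\infty}4^{-j}\beta(2^jc,2^jc')
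\]
exists, is bilinear, and satisfies $B\approx\beta$. A second application of \eqref{eq:principal} replaces $A_c$ and $A_{c'}$ by $A$ and $A'$.
\end{proof}

\begin{definition}
We set $\hh(c)=B(c,c)$. If $g=0$, we set $\hh=0$.
\end{definition}

This is the N\'eron-Tate height (see \citet{Mumford}), but we only use what is proved here. By bilinearity, $B$ extends to $J(\kb)\otimes\Q$. By Lemma~\ref{lem:pairing}(3) and Remark~\ref{rem:short}, the class of a short divisor has small canonical height.

\subsection{Small Representatives}
We use Siegel's lemma in the form of \citet{BV}: a subspace $W\subset k^M$ of dimension $s\geq1$ contains a vector $t\neq0$ with
\[
h(t)\le\frac{h_2(W)}{s}+\frac{\log|\disc k|}{2[k:\Q]}.
\]
Here, $h_2(W)$ is the height of the Pl\"ucker vector of $W$, with Euclidean norms at the infinite places. It agrees with the height of the annihilator of $W$. If $M$ is small, then $h_2(W)\approx h(W)$, where $h(W)$ is defined with maximum norms.

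\begin{theorem}\label{thm:small}
Let $c$ be the class of a $k$-rational divisor of degree zero. Then $\hh(c)\geq0$, and $c$ contains a $k$-rational divisor $E'-3H$ with $E'$ effective and
\[
h(E')\lesssim\hh(c).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:degrees}, the class $3H-c$ is very ample. So it contains a $k$-rational divisor $E=P_1+\dots+P_r$, where $r=3n$, and where the $P_i$ are distinct and not in $H$. We have no bound for $h(E)$, but this number will cancel out. Let $W=L(6H-E)\subset V_6$. By Riemann-Roch and \eqref{eq:degrees},
\[
s:=\dim W=3n+1-g=(3-\gamma/2)\,n .
\]
We proceed in three steps.

\emph{Step 1}: We show that
\begin{equation}\label{eq:hW}
h(W)\lesssim6h(E)-\sum_{i<j}\langle P_i,P_j\rangle .
\end{equation}
The evaluations at $P_1,\dots,P_r$ form a basis for the annihilator of $W$. Its Pl\"ucker coordinates are the determinants $\det(t_a(P_b))$, where $t_1,\dots,t_r$ are taken from our basis for $V_6$. Fix such a determinant and a place $w$. Regard the determinant as a function on $C^r$, with the norm induced by $\|\cdot\|$ in each variable. Let $\Phi_i$ be the supremum of this norm if the first $i$ points vary and the others are $P_{i+1},\dots,P_r$. Then $\Phi_r\ll1$.

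In the $i$th variable, the determinant is an element $t$ of $V_6\otimes\CC_w$ which vanishes at $P_{i+1},\dots,P_r$, and $|t|\ll\Phi_i$ by Lemma~\ref{lem:norm}(2). Proposition~\ref{prop:factor} and $\delta\ll1$ give $\Phi_{i-1}\ll\Phi_i\prod_{j>i}\delta(P_i,P_j)$. Hence, $\Phi_0\ll\prod_{i<j}\delta(P_i,P_j)$. Summing over $w$ and using Lemma~\ref{lem:pairing}(1), we get \eqref{eq:hW}.

\emph{Step 2}: We evaluate the sum in \eqref{eq:hW}. Lemma~\ref{lem:pairing}(5), applied to $1\in V_1$, gives $\langle E,H\rangle\approx h(E)$ and $\langle H,H\rangle\approx0$. By Proposition~\ref{prop:tate} and Lemma~\ref{lem:pairing}(2),
\[
-\hh(c)\approx\langle E-3H,E-3H\rangle\approx2\sum_{i<j}\langle P_i,P_j\rangle-(6+\gamma)h(E).
\]
Substituting this into \eqref{eq:hW}, we obtain
\[
h(W)\lesssim\Big(3-\frac\gamma2\Big)h(E)+\frac{\hh(c)}2=\frac sn\,h(E)+\frac{\hh(c)}2 .
\]

\emph{Step 3}: By Siegel's lemma, there is a non-zero $t\in W$ with $h(t)\lesssim h(E)/n+\hh(c)/(2s)$. Its zero divisor is of type $E+E'$, with $E'$ effective and $k$-rational, and $E'-3H$ belongs to $c$. By Lemma~\ref{lem:pairing}(4),
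\[
0\le h(E')\approx n\,h(t)-h(E)\lesssim\frac n{2s}\,\hh(c).
\]
The error term does not depend on $c$. Applying the inequality to the multiples of $c$, we see that $\hh(c)\geq0$. Since $n\le2s$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Since $C(k)\neq\emptyset$, each class in $J(k)$ contains a $k$-rational divisor. Now combine Theorem~\ref{thm:small} with Remark~\ref{rem:short}. For a torsion class, we have $\hh(c)=0$ by bilinearity.
\end{proof}

\section{Principal and Torsion Divisors via Doubling and Reduction}\label{sec:torsion}

In this section, the genus is arbitrary again, and $P_0\in C(k)$ is given.

\subsection{Reducing a Divisor With Large Multiplicities}
Let $D$ be a divisor of degree zero, supported on the closed points $Q_i$. We write $D=\sum_ia_iA_i$, with $a_i\geq0$ and $A_i=\pm(Q_i-\deg(Q_i)P_0)$. The $A_i$ are short.

\begin{algorithm}[ht]
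\caption{\texttt{ReduceByDoubling}}\label{alg:reduce}
\begin{algorithmic}[1]
\REQUIRE $D=\sum_ia_iA_i$, with binary expansions $a_i=\sum_{j=0}^l\epsilon_{ij}2^j$.
\ENSURE $\red(D)$ and $\phi_0,\dots,\phi_l\in k(C)$ with $D=\red(D)+\dv\prod_j\phi_j^{2^j}$.
\STATE $R_{l+1}=0$
\FOR{$j=l,\dots,0$}
\STATE $A=2R_{j+1}+\sum_i\epsilon_{ij}A_i$
\STATE compute $R_j=\red(A)$ and $\phi_j$ with $\dv\phi_j=A-R_j$
\ENDFOR
\RETURN $R_0,\phi_0,\dots,\phi_l$
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:reduce}
Algorithm~\ref{alg:reduce} is correct. Its running time is polynomial in $\hh([D])$ and the length of the input, with the $a_i$ written in binary.
\end{proposition}

\begin{proof}
The sum $\sum_j2^j\dv\phi_j$ telescopes to $D-R_0$, which proves correctness. By induction, $[R_j]=\sum_i\lfloor a_i/2^j\rfloor[A_i]$. In $J(k)\otimes\Q$, we thus have
\[
[R_j]=2^{-j}[D]-\sum_i\{a_i/2^j\}\,[A_i],
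\]
where $\{\cdot\}$ denotes the fractional part. Since $\hh^{1/2}$ is a seminorm by Theorem~\ref{thm:small},
\[
\hh([R_j])^{1/2}\le\hh([D])^{1/2}+\sum_i\hh([A_i])^{1/2}.
\]
The last sum is small. By Theorem~\ref{thm:C} and Remark~\ref{rem:red}, the bit sizes of all $R_j$ are bounded by one and the same polynomial in $\hh([D])$ and the length of the input. So each pass through the loop takes polynomial time.
\end{proof}

\begin{example}
In Example~\ref{ex:main}, let $P_0$ be the point at infinity, let $P=(2,3)$, and let $D=6(P-P_0)$. The algorithm finds $R_2=P-P_0$, $R_1=(-1,0)-P_0$, and $R_0=0$, with
\[
\phi_2=1,\qquad\phi_1=\frac{(y-2x+1)(y-x-1)}{x(x+1)},\qquad\phi_0=x+1.
\]
The functions $\phi_0$ and $\phi_1$ are those in the first two logarithms of the example.
\end{example}

\begin{remark}
Let $D$ be a divisor of any degree $e$, with multiplicities in binary. Applying the algorithm to $D-eP_0$, we get
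\[
L(D)=\prod_j\phi_j^{-2^j}\cdot L(R_0+eP_0).
\]
So a basis for $L(D)$ in product form can be found in time polynomial in the length of the input, $|e|$, and $\hh([D-eP_0])$.
\end{remark}

\subsection{Annihilating the Torsion}
As in the classical algorithms, we reduce modulo a prime. The prime can be chosen small, which allows us to count points in polynomial time.

\begin{proposition}\label{prop:N}
In polynomial time, we can compute an integer $N\geq1$ which annihilates the torsion subgroup of $J(k)$.
\end{proposition}

\begin{proof}
Let $b$ be the monic square-free part of $\disc_Yf$. Choose the least odd prime $p$ such that $p$ does not divide the discriminant of the minimal polynomial of $\theta$, the coefficients of $f$ and $b$ are integral above $p$, and both $\disc b$ and the leading coefficient of $\disc_Yf$ are units above $p$. The excluded primes divide an integer of small bit size, so $p$ is small. Factoring the minimal polynomial of $\theta$ modulo $p$ by Berlekamp's algorithm, we find an unramified prime $\mathfrak p$ above $p$, with local ring $\cO$ and residue field $\mathbb F_{p^a}$.

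Let $\mathcal C$ be the normalization of $\mathbb P^1_{\cO}$ in $k(C)$. The divisor $V(b)\cup\{\infty\}$ is \'etale over $\cO$. Above its complement, $\mathcal C$ is defined by $f$ and is \'etale. Along the divisor, $\mathcal C$ is tamely ramified since the generic points have characteristic zero. By Abhyankar's lemma \citep[Expos\'e XIII, Section 5]{SGA1}, $\mathcal C$ is, \'etale locally, obtained by extracting a root of an equation of the divisor. It is therefore smooth over $\cO$. Its special fiber $\overline C$ is geometrically connected, and is the smooth model of the curve $\overline f=0$. Since $\mathfrak p$ is unramified and $p$ is odd, the torsion subgroup of $J(k)$ injects into the group of $\mathbb F_{p^a}$-points of the Jacobian of $\overline C$ \citep[Appendix]{Katz}. Let $N$ be the order of this group. Then $N=L_{\overline C}(1)$, where $L_{\overline C}(Z)$ is the numerator of the zeta function of $\overline C$.

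By \citet{LW}, the zeta function of an affine plane curve of degree $d$ over $\mathbb F_{p^a}$, singular or not, can be computed deterministically in time polynomial in $p$, $a$, and $d$. For the curve $\overline f=0$, it differs from that of $\overline C$ by factors $(1-Z^e)^{\pm1}$. As the zeros of $L_{\overline C}$ have absolute value $p^{-a/2}$, we obtain $L_{\overline C}$ by discarding the cyclotomic factors of the numerator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $D$ is principal, then $\hh([D])=0$. By Proposition~\ref{prop:reduce}, Algorithm~\ref{alg:reduce} then stops within a number of steps given by a fixed polynomial in the length of the input. For (1), run the algorithm for this number of steps. The divisor $D$ is principal iff the algorithm has stopped and $R_0=0$. For (2), compute $N$ as in Proposition~\ref{prop:N}, and apply (1) to $ND$.
\end{proof}

\section{Integration of Algebraic Functions: The Algorithmic Point of View}\label{sec:integration}

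Let $\omega$ be a differential of $k(C)$. We write $\Sigma\subset C(\kb)$ for its set of poles, and $\rho_P\in k(P)$ for its residue at $P$. We identify $\Q^\Sigma$ with the space of divisors with rational coefficients supported on $\Sigma$, and give it the standard scalar product. Set
\[
\Lambda=\Big\{(a_P)\in\Q^\Sigma\ \Big|\ \sum_Pa_P\rho_P=0\Big\}.
\]

\begin{lemma}\label{lem:span}
Suppose that $\omega=du+\sum_jc_j\,d\psi_j/\psi_j$ in $\CC(C)$, with $\Q$-linearly independent $c_j$. Then the divisors $\dv\psi_j$ span $\Lambda^\perp$.
\end{lemma}

\begin{proof}
The residue of $\omega$ at any point $P$ is $\sum_jc_j\operatorname{ord}_P\psi_j$. By the independence of the $c_j$, each $\dv\psi_j$ is supported on $\Sigma$, and a vector lies in $\Lambda$ iff it is orthogonal to all $\dv\psi_j$.
\end{proof}

The classical method works with a basis for $\Lambda^\perp$ over a splitting field of $\Sigma$. We will use a spanning set instead, each element of which is defined over the field of a single pole.

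\subsection{Linear Relations Between the Residues}
For an algebraic number $\beta$, let $\tr\beta$ be the mean of its conjugates over $\Q$. This is a $\Q$-linear function of $\beta$, and it can be read off from the minimal polynomial.

\begin{lemma}\label{lem:relations}
A vector $(a_P)\in\Q^\Sigma$ lies in $\Lambda$ iff
\[
\sum_Pa_P\tr(\rho_P\,\rho_{P'}^{\,e})=0\quad\text{for all }P'\in\Sigma\text{ and }0\le e<[\Q(\rho_{P'}):\Q].
\]
In particular, $\Lambda$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
Let $L$ be a Galois number field containing all residues, with group $\Gamma$, and let $U=\sum_P\Q(\rho_P)\subset L$. The equations say that $z=\sum_Pa_P\rho_P\in U$ is orthogonal to $U$ under the trace form. We have to show that this forces $z=0$.

Identify $L\otimes\CC$ with $\CC^\Gamma$. The trace form becomes the standard bilinear form, and $\Q(\rho_P)\otimes\CC$ becomes the space of functions which are constant on the cosets of the stabilizer of $\rho_P$. So $U\otimes\CC$ is stable under complex conjugation of the coordinates. Hence, $z$ is orthogonal to $\overline z$, that is, $\sum_{\sigma\in\Gamma}|\sigma z|^2=0$.

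Each coefficient of the linear system involves only two residues, and can thus be computed in polynomial time.
\end{proof}

Let $\Pi$ be the orthogonal projector from $\Q^\Sigma$ onto $\Lambda^\perp$, let $N_0$ be a common denominator of its entries, and set
\[
D_P=N_0\,\Pi(P)\qquad\text{for }P\in\Sigma.
\]
The bit sizes of $N_0$ and of the multiplicities of the $D_P$ are small.

\begin{lemma}\label{lem:projector}
Each $D_P$ is a divisor of degree zero which is rational over $k(P)$. We have $\sigma D_P=D_{\sigma P}$ for all $\sigma\in\operatorname{Gal}(\kb/k)$, and
\[
\sum_P\rho_PD_P=N_0\sum_P\rho_PP.
\]
\end{lemma}

\begin{proof}
By the residue theorem, $(1,\dots,1)\in\Lambda$. So $\deg D_P=0$. The Galois group acts on $\Q^\Sigma$ by permutation matrices, and it preserves $\Lambda$ since $\sigma\rho_P=\rho_{\sigma P}$. Hence, it commutes with $\Pi$. This gives $\sigma D_P=D_{\sigma P}$ and the rationality of $D_P$. Finally, the vector $(\rho_P)$ lies in $\Lambda^\perp\otimes\CC$, so it is fixed by $\Pi$.
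\end{proof}

\subsection{Summary of the Algorithm}
Algorithm~\ref{alg:integrate} puts the pieces together.

\begin{algorithm}[ht]
\caption{\texttt{Integrate}}\label{alg:integrate}
\begin{algorithmic}[1]
\REQUIRE $k$, $f$, and a differential $\omega$ of $k(C)$.
\ENSURE An elementary expression for $\int\omega$, or \texttt{false} if there is none.
\STATE compute $\Sigma$, the $\rho_P$, $\Lambda$, $N_0$, and the $D_P$
\STATE choose a set $\Sigma_0$ of representatives for the Galois orbits in $\Sigma$
\FOR{$P\in\Sigma_0$}
\STATE apply Theorem~\ref{thm:B} to $D_P$, over $k(P)$ and with $P_0=P$
\IF{$D_P$ is not torsion}
\RETURN \texttt{false} \label{line:torsion}
\ENDIF
\STATE obtain $N_P$ and $\phi_{P,j}\in k(P)(C)$ with $N_PD_P=\dv\prod_j\phi_{P,j}^{2^j}$
\STATE $c_{P,j}=2^j\rho_P/(N_0N_P)$ for all $j$
\ENDFOR
\STATE $\omega'=\omega-\sum_{P\in\Sigma_0}\sum_j\Tr_{k(P)/k}\big(c_{P,j}\,d\phi_{P,j}/\phi_{P,j}\big)$
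\STATE solve $du=\omega'$ for $u\in L(G)$, where $G$ is the polar divisor of $\omega'$
\IF{there is no solution}
\RETURN \texttt{false} \label{line:exact}
\ENDIF
\RETURN $u+\sum_{P\in\Sigma_0}\sum_j\sum_{\sigma}\sigma(c_{P,j})\log\sigma(\phi_{P,j})$, where $\sigma$ runs over the $k$-embeddings of $k(P)$ into $\CC$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If Algorithm~\ref{alg:integrate} returns an expression, then its differential is $\omega$ by construction.

Conversely, suppose that $\int\omega$ is elementary. By Theorem~\ref{thm:liouville}, Remark~\ref{rem:indep}, and Lemma~\ref{lem:span}, the space $\Lambda^\perp$ is spanned by principal divisors. So each $D_P$ is torsion, and line~\ref{line:torsion} is not reached. By Lemma~\ref{lem:projector}, the differential $\omega-\omega'$ has the residue divisor $N_0^{-1}\sum_{P\in\Sigma}\rho_PD_P=\sum_P\rho_PP$. Hence, all residues of $\omega'$ vanish. Since $\int\omega'$ is elementary as well, Lemma~\ref{lem:span} applies to $\omega'$, and shows that the corresponding $\psi_j$ are constant. So $\omega'=du$ for some $u\in\CC(C)$, and necessarily $u\in L(G)\otimes\CC$. This is a linear system for $u$ with coefficients in $k$, which therefore has a solution over $k$. So line~\ref{line:exact} is not reached either.

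As for the running time, the first line is covered by Lemmas~\ref{lem:tools} and~\ref{lem:relations}. Each $k(P)$ has small degree. To write $D_P$ in terms of closed points over $k(P)$, we decompose $\Sigma$ over $k(P)$ and identify one point $P'\in\Sigma$ in each closed point. This takes place in the fields $k(P,P')$. Each pass through the loop then takes polynomial time by Theorem~\ref{thm:B}. The differential $\omega'$ is a sum of a small number of short differentials, so it is computed in polynomial time. The remaining steps are covered by Lemma~\ref{lem:tools} and linear algebra.
\end{proof}

\subsection{Two Problems of Abel}
We conclude with two classical questions which reduce to the torsion problem.

\begin{corollary}
The following can be decided in polynomial time:
\begin{enumerate}
\item Given $\varphi\in k(C)$, does the equation $dz/dx=\varphi z$ have a non-zero algebraic solution?
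\item Given a square-free $q\in k[X]$ of positive even degree, does the Pell equation $U^2-qV^2=1$ have a solution in $\CC[X]$ with $V\neq0$?
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), set $\omega=\varphi\,dx$. Taking norms and extracting roots, we see that a solution exists iff $e\omega=d\psi/\psi$ for some integer $e\geq1$ and some $\psi\in\CC(C)^*$. This requires that the residues are rational, say with common denominator $N_0$, and that $D=N_0\sum_P\rho_PP$ is torsion. If so, Theorem~\ref{thm:B} gives $N$ and $\psi_0=\prod_j\phi_j^{2^j}$ with $ND=\dv\psi_0$. For any $e$ and $\psi$ as above, $\psi^{NN_0}/\psi_0^e$ is constant. So a solution exists iff $NN_0\,\omega=\sum_j2^jd\phi_j/\phi_j$, which we can test.

For (2), note that the norm of a unit $U+V\sqrt q$ of $\CC[X,\sqrt q]$ is a non-zero constant, which can be scaled to $1$. So a solution exists iff this ring has a non-constant unit. This holds iff the difference of the two points at infinity of the curve $Y^2=q$ is torsion. Apply Theorem~\ref{thm:B} over the field of these points.
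\end{proof}

\end{document}
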